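\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\GT}{G_{\mathrm{T}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}

\title{Effective character rigidity for higher rank lattices}
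\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group of real rank $r\ge 2$. We prove that a character of $\Gamma$ of dimension $d$ has absolute value at most $C\|\gamma\|^C(\log d)^{-(r-1)/2}$ at every non-central element $\gamma$. The bound extends to irreducible lattices in semisimple groups with a Kazhdan factor, and an averaged form of it is uniform over all lattices. As applications we bound the index in Margulis' normal subgroup theorem and obtain a rate of Benjamini--Schramm convergence for all lattices in a higher rank simple group. The proof uses neither boundary theory nor the congruence subgroup property.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{character} of a countable group $\Gamma$ is an extreme point of the convex set of positive definite class functions $\varphi$ with $\varphi(e)=1$. The basic example is $\varphi=\frac1d\tr\pi_0$, where $\pi_0$ is an irreducible unitary representation of finite dimension $d$. In that case we write $\dim\varphi=d$. For every other character we write $\dim\varphi=\infty$.

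Two vanishing theorems govern the characters of a higher rank lattice. \emph{Character rigidity} says that an infinite-dimensional character is zero off the center \cite{Bek07,Pet14,BH21,BBHP22,BBH23}. Levit, Slutsky and Vigdorovich \cite{LSV23} deduced that the finite-dimensional characters tend to zero off the center. Their argument relies on compactness and gives no rate. Our main result is an inequality that contains both statements.

Throughout, $G$ is a connected semisimple Lie group with finite center and without compact factors. Let $\GT$ be the product of those simple factors of $G$ that have property (T). We always assume that
\[
r:=\operatorname{rank}_\R(\GT)\ge2 .
\]
Fix a Euclidean norm on the Lie algebra $\fg$ of $G$ and put $\|g\|=\max(\|\Ad g\|,\|\Ad g^{-1}\|)$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be an irreducible lattice in $G$. There is a constant $C=C(\Gamma)$ such that
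\begin{equation}
|\varphi(\gamma)|\le\frac{C\|\gamma\|^C}{(\log\dim\varphi)^{(r-1)/2}}
\end{equation}
for every character $\varphi$ of $\Gamma$ with $2\le\dim\varphi\le\infty$ and every $\gamma\in\Gamma\setminus\mathrm{Z}(G)$.
\end{thm}

The hypothesis $r\ge2$ is the one made in \cite[Theorem 1.1]{LSV23}, namely that $G$ has higher rank and some simple factor is Kazhdan.\footnote{If $G$ has higher rank and contains an irreducible lattice, then by arithmeticity all its factors have the same complex type. A Kazhdan factor of rank one has type $C_n$ with $n\ge3$ or type $F_4$, and every non-compact simple group of these types is Kazhdan.} As $\Gamma$ has finitely many characters in each finite dimension \cite[\S5]{LSV23}, we recover that theorem with a rate.

When $G$ is simple, the proof covers the case $\dim\varphi=\infty$ and so gives a new proof of character rigidity. When $G$ is not simple, we quote that case from \cite{BBHP22,BBH23}.

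\subsection*{Finite quotients}
Margulis' normal subgroup theorem \cite{Mar91} says that the normal closure $\langle\!\langle\gamma\rangle\!\rangle$ of a non-central element has finite index. We bound this index.

\begin{cor}\label{cor:nst}
Let $\Gamma$ be an irreducible lattice in $G$. There is a constant $C=C(\Gamma)$ such that the following hold for every $\gamma\in\Gamma\setminus\mathrm{Z}(G)$.
\begin{enumerate}
\item If $\Lambda<\Gamma$ is a proper subgroup of finite index, then the proportion of points of $\Gamma/\Lambda$ fixed by $\gamma$ is at most $C\|\gamma\|^C(\log[\Gamma:\Lambda])^{-(r-1)}$.
\item $[\Gamma:\langle\!\langle\gamma\rangle\!\rangle]\le\exp(C\|\gamma\|^C)$.
\end{enumerate}
\end{cor}

\subsection*{Varying the lattice}
Theorem \ref{thm:main} and Corollary \ref{cor:nst} follow from a statement whose constant depends only on $G$. Let $\fg_i$ run over the Lie algebras of the simple factors of $\GT$. The \emph{height}
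\[
\hgt(g)=\max\Big\{\|g\|,\ \max_i\|(\Ad g-1)|_{\fg_i}\|^{-1}\Big\}\in[1,\infty]
\]
measures the size of $g\in G$ as well as its proximity to the center in each Kazhdan factor. Given a character $\varphi$ of a lattice $\Gamma$ and a number $T\ge2$, define a function on $X=G/\Gamma$ by
\[
M_T(x\Gamma)=\max\{|\varphi(\gamma)|\,:\,\gamma\in\Gamma,\ \hgt(x\gamma x^{-1})\le T\},\qquad\max\emptyset=0 .
\]
Let $m$ be the invariant probability measure on $X$.

\begin{thm}\label{thm:uniform}
There is a constant $C=C(G)$ such that for every irreducible lattice $\Gamma$ in $G$, every character $\varphi$ of $\Gamma$ and every $T\ge2$,
\begin{equation}
\int_XM_T^2\,dm\le\frac{T^C}{\big(\log(2+\dim\varphi\cdot\covol\Gamma)\big)^{r-1}}.
\end{equation}
\end{thm}

For the trivial character this makes the Benjamini--Schramm convergence theorem of \cite{ABB17} effective. Write $M_{<\varrho}$ for the set of points of a locally symmetric orbifold $M$ at which the injectivity radius is less than $\varrho$.

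\begin{cor}\label{cor:bs}
Let $G$ be simple and center-free, with maximal compact subgroup $K$. There is a constant $C=C(G)$ such that for every lattice $\Gamma$ in $G$ and every $\varrho\ge1$ the space $M=K\backslash G/\Gamma$ satisfies
\[
\frac{\vol(M_{<\varrho})}{\vol(M)}\le\frac{e^{C\varrho}}{(\log(2+\vol M))^{r-1}}.
\]
\end{cor}

In particular, there is a constant $c=c(G)>0$ such that the injectivity radius is at least $c\log\log\vol M$ on most of $M$, once the volume is large. The lattice and the representation may also vary together. This gives a twisted limit multiplicity theorem.

\begin{cor}\label{cor:plancherel}
Let $G$ be simple and center-free. Fix an identity neighborhood $\mathcal U\subset G$ and a function $f\in C_c^\infty(G)$. Let $\Gamma$ be a cocompact lattice all of whose conjugates meet $\mathcal U$ trivially, and let $\pi_0$ be an irreducible unitary representation of $\Gamma$ of finite dimension $d$. Then
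\[
\frac{\tr\big((\Ind_\Gamma^G\pi_0)(f)\big)}{d\cdot\covol\Gamma}=f(e)+O_{f,\mathcal U}\Big(\big(\log(2+d\cdot\covol\Gamma)\big)^{-(r-1)/2}\Big).
\]
\end{cor}

\subsection*{Relation to earlier work}
The qualitative theory begins with the theorems of Margulis \cite{Mar91} and of Stuck and Zimmer \cite{SZ94}. It has recently been extended to many groups without a Kazhdan factor \cite{DGGHL25,MY26}, which we do not treat here.

Most of the known rates are arithmetic. There are Gluck's bounds for finite groups of Lie type \cite{Glu93}, and there are power savings for the permutation characters of \emph{congruence} subgroups \cite{ABB17,FL18}. See \cite{FHR26} for Benjamini--Schramm convergence of arithmetic spaces. These power savings are stronger than our bounds where they apply, and we do not expect the logarithmic rate to be optimal. However, they reach all finite quotients only through the congruence subgroup property. To our knowledge that property is open for the cocompact lattices in $\mathrm{SL}_3(\R)$, and no rate was known for the characters of these lattices. On the geometric side, Gekhtman, Machado, Solan and Yifrach have an effective version, with an iterated logarithmic rate, of the theorem of Fr\k{a}czyk and Gelander \cite{FG23} on subgroups of infinite covolume.

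\subsection*{Loops and spectral gap}
Here is the idea of the proof for the trivial character. Fix a long regular diagonal element $a\in G$, choose $z\in X$ at random, and consider the law of the pair $(az,z)$. Suppose that the points with a short non-trivial stabilizer element, which we call a \emph{loop}, have substantial measure. By mixing, a typical path from $z$ to $az$ along a singular direction passes many loops.

Going once around a loop produces another path with nearly the same endpoints. It corresponds to $\ell a$ in place of $a$, where the \emph{holonomy} $\ell$ belongs to the centralizer of the singular direction. Since there are many loops to choose from, this surgery almost preserves the measure. Hence the law of $(az,z)$ is almost invariant under $\ell$ acting on the first coordinate. In higher rank the holonomies generate $\GT$, so by property (T) this law is spread over all of $X\times X$. This bounds the covolume in terms of $a$. For a general character we replace functions on $X\times X$ by fields of operators, and a loop counts with weight $|\varphi(\gamma)|^2$.

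The use of singular elements and their centralizers goes back to Margulis' factor theorem, and our surgery can be viewed as a finitary substitute for that theorem. Peterson \cite{Pet14} brought the factor theorem to fields of operators. The role of the conjugation representation is taken from \cite{LSV23}.

\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we fix notation and record the consequence of spectral gap that we need. In \S\ref{sec:obs} we show that almost invariance bounds the dimension and the covolume. The surgery is carried out in \S\ref{sec:loops}. The results stated above are proved in \S\ref{sec:proofs}.

\section{Characters and induced representations}\label{sec:prelim}

Until the end of the proof of Theorem \ref{thm:uniform}, the letter $C$ denotes a constant that depends only on $G$ and may change from line to line. As $T\ge2$, constant factors can be absorbed into $T^C$.

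We may assume that the norm on $\fg$ comes from a Cartan involution. Let $|g|$ be the distance from $g$ to $e$ in the associated right-invariant Riemannian metric. Then
\[
|gh|\le|g|+|h|,\qquad|g^{-1}|=|g|,\qquad|hgh^{-1}|\le\|h\|\,|g|.
\]
A ball of radius $t$ has volume at most $Ce^{Ct}$, and $\|g\|\le T$ implies $|g|\le C\log T$. For $0<\eta\le1$ fix a smooth probability density $\psi_\eta$ on $G$, supported in $\{|g|\le\eta\}$, whose derivatives of order $j$ are $O_j(\eta^{-\dim G-j})$.

\subsection*{Roots and Levi subgroups}
Let $\fa$ be a maximal split abelian subalgebra of the Lie algebra of $\GT$, compatible with the Cartan involution. Let $\Phi^+$ be a system of positive roots of $\fa$ and let $\Pi$ be the set of simple roots. For each $\alpha\in\Pi$ we use the following notation.
\begin{itemize}
\item $\fa_\alpha=\ker\alpha$. Its dimension is $r-1\ge1$.
\item $L_\alpha$ is the centralizer of $\fa_\alpha$ in $G$.
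\item $V_\alpha^\pm$ is the unipotent subgroup with roots $\pm(\Phi^+\setminus\R\alpha)$.
\item $\fh_\alpha$ is the unique non-compact simple ideal of the Lie algebra of $L_\alpha\cap\GT$, and $H_\alpha$ is the corresponding connected subgroup.
\end{itemize}
The group $L_\alpha$ normalizes $V_\alpha^\pm$ and $H_\alpha$. The product map $V_\alpha^-\times L_\alpha\times V_\alpha^+\to G$ is a diffeomorphism onto an open set, and so is the product map in the opposite order. The algebra $\fh_\alpha$ contains the root spaces of $\pm\alpha$. Therefore the subgroups $H_\alpha$ together generate $\GT$.

Fix bounded non-empty open sets $B_\alpha\subset\fa_\alpha$ and then an element $W_0\in\fa$ such that
\begin{equation}\label{eq:box}
\beta(W)\ge1\quad\text{and}\quad\beta(W_0-W)\ge1\qquad\forall\alpha\in\Pi,\ W\in B_\alpha,\ \beta\in\Phi^+\setminus\R\alpha .
\end{equation}
For an integer $n\ge1$ put $a_n=\exp(nW_0)$.

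\subsection*{The GNS data}
Let $\Gamma$ be an irreducible lattice in $G$ and let $\varphi$ be a character of $\Gamma$. In \S\S\ref{sec:prelim}--\ref{sec:loops} we assume that \emph{either $G$ is simple or $\varphi$ is finite-dimensional}.

The GNS construction gives a Hilbert space $\cH$, commuting unitary representations $\pi$ and $\rho$ of $\Gamma$ on $\cH$, and a cyclic unit vector $\xi$ with
\[
\pi(\gamma)\xi=\rho(\gamma^{-1})\xi,\qquad\varphi(\gamma)=\langle\pi(\gamma)\xi,\xi\rangle .
\]
Inner products are linear in the first variable. We use two standard facts.
\begin{itemize}
\item The invariant vectors of the conjugation representation $c(\gamma)=\pi(\gamma)\rho(\gamma)$ are the multiples of $\xi$ \cite[Corollary 3.2]{LSV23}.
\item A non-zero Hilbert--Schmidt operator commutes with $\pi(\Gamma)$ only if $d=\dim\varphi$ is finite \cite[Corollary 2.4]{LSV23}. In that case $\cH=\C^d\otimes\C^d$ and $\pi=\pi_0\otimes1$ with $\pi_0$ irreducible.
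\end{itemize}

\subsection*{Induced representations}
Given a unitary representation $\theta$ of $\Gamma$, let $\Ind\theta$ be the space of functions $Y$ on $G$ with $Y(x\gamma)=\theta(\gamma)^{-1}Y(x)$ and $\int_X\|Y\|^2\,dm<\infty$. The group $G$ acts on it by $(gY)(x)=Y(g^{-1}x)$. The constant function $\xi$ is a unit vector of $\Ind c$, which we denote by $\one$.

\begin{lemma}\label{lem:inv}
Assume that $G$ is simple or that $\theta$ is finite-dimensional. Then a vector of $\Ind\theta$ that is invariant under a simple factor of $G$ is a constant function, whose value is $\theta$-invariant.
\end{lemma}

\begin{proof}
It suffices to show that such a vector is $G$-invariant, so we may assume that $\theta$ is finite-dimensional. The vectors invariant under a simple factor $G_i$ form a $G$-invariant subspace. If $Y$ and $Y'$ belong to it, then $\langle Y(x),Y'(x)\rangle$ is a $G_i$-invariant function on $X$. As $\Gamma$ is irreducible, this function is constant almost everywhere. So an orthonormal family in the subspace is orthonormal at almost every point, and the subspace has dimension at most $\dim\theta$. Finally, every finite-dimensional unitary representation of $G$ is trivial.
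\end{proof}

Let $\cS(U)$ denote the Sobolev norm of a smooth vector $U$, that is, the sum of the norms of its derivatives up to a fixed large order that depends only on $G$. We need the uniform decay of matrix coefficients for a simple Kazhdan group $G_i$; see \cite{Cow79} and \cite[Theorem 3.4]{KM99}. It says that there is a constant $\kappa>0$ such that in every unitary representation of $G_i$ without invariant vectors,
\begin{equation}\label{eq:decay}
|\langle\exp(W)U,U'\rangle|\le Ce^{-\kappa\|W\|}\cS_i(U)\cS_i(U')\qquad\forall W\in\fa\cap\fg_i .
\end{equation}
Here $\cS_i$ involves only the derivatives along $G_i$.

\begin{lemma}\label{lem:average}
Let $\alpha\in\Pi$ and $n\ge1$. Let $\mathbb E_b$ denote the average over $b=\exp(nW)$, with $W$ uniformly distributed in $B_\alpha$. Then every smooth vector $U\in\Ind c$ satisfies
\[
\big\|\mathbb E_b\,bU-\langle U,\one\rangle\one\big\|\le Cn^{-(r-1)/2}\cS(U).
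\]
\end{lemma}

\begin{proof}
We may assume that $U\perp\one$. By Lemma \ref{lem:inv}, no simple factor has an invariant vector in $\one^\perp$. Given $W\in\fa$, apply \eqref{eq:decay} to the factor in which $W$ has its largest component. The other components do not affect $\cS_i$. After decreasing $\kappa$ we get $|\langle\exp(W)U,U\rangle|\le Ce^{-\kappa\|W\|}\cS(U)^2$. This bound is integrable over $\fa_\alpha$. Expanding the square gives $\|\mathbb E_b\,bU\|^2\le C\cS(U)^2/\vol(nB_\alpha)$.
\end{proof}

\section{Observables and almost invariance}\label{sec:obs}

\begin{defn*}
An \emph{observable} is a weakly Borel function $R$ from $G\times G$ to the self-adjoint operators on $\cH$ of norm at most one, such that
\begin{equation}\label{eq:equiv}
R(x\gamma,z\gamma')=\big(\pi(\gamma)\rho(\gamma')\big)^{-1}R(x,z)\,\pi(\gamma)\rho(\gamma')\qquad\forall\gamma,\gamma'\in\Gamma .
\end{equation}
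It is \emph{Lipschitz} if $\|R(gx,hz)-R(x,z)\|\le|g|+|h|$ for all $g,h,x,z\in G$.
\end{defn*}

For an observable $R$ and an element $g\in G$ put
\begin{equation}
Y_g^R(z)=R(gz,z)\xi,\qquad\omega_g(R)=\int_X\langle R(gz,z)\xi,\xi\rangle\,dm(z).
\end{equation}
By \eqref{eq:equiv} the function $Y_g^R$ belongs to $\Ind c$. It has norm at most one, and $\omega_g(R)=\langle Y_g^R,\one\rangle$ is real. For the trivial character, $\omega_g$ is the law of the pair $(gz,z)$. We measure the failure of invariance by
\begin{equation}
N_n(g)=\sup\{|\omega_{ga_n}(R)-\omega_{a_n}(R)|\,:\,R\text{ is a Lipschitz observable}\}.
\end{equation}

\begin{lemma}\label{lem:N}
For all $g,h\in G$ we have
\[
N_n(g)\le\min(2,|g|),\qquad N_n(gh)\le N_n(g)+\|g\|N_n(h),\qquad N_n(g^{-1})\le\|g\|N_n(g).
\]
\end{lemma}

\begin{proof}
The first inequality is immediate. Put $R_g(x,z)=R(gx,z)$. If $R$ is a Lipschitz observable then so is $R_g/\|g\|$, and $\omega_{gh}(R)=\omega_h(R_g)$ for all $h$. The other two inequalities follow.
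\end{proof}

The next proposition adapts to our setting the familiar argument that amenability and property (T) imply finiteness.

\begin{prop}\label{prop:dimension}
There are a compact set $\cK\subset\GT$ and a number $\varepsilon_0>0$, depending only on $G$, with the following property. If $N_n\le\varepsilon_0$ on $\cK$, then $\dim\varphi\cdot\covol\Gamma\le Ce^{Cn}$.
\end{prop}

\begin{proof}
Write $a=a_n$. Let $F$ be the density of $hah'^{-1}$, where $h$ and $h'$ are independent with density $\psi_1$. Let $P_\gamma$ be the orthogonal projection onto $\C\pi(\gamma)\xi$, and define
\[
\sigma(x,z)=\covol\Gamma\cdot\sum_{\gamma\in\Gamma}F(x\gamma z^{-1})P_\gamma .
\]
This is a finite sum of positive operators, and it satisfies \eqref{eq:equiv}. For $k\in G$ put $\sigma_k(x,z)=\sigma(k^{-1}x,z)$. Since $\langle R(x\gamma,z)\xi,\xi\rangle=\tr(P_\gamma R(x,z))$, unfolding the integral over $x$ gives
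\begin{equation}\label{eq:unfold}
\int_{X\times X}\tr(\sigma_kR)\,dm\,dm=\int_GF(g)\,\omega_{kg}(R)\,dg
\end{equation}
for every observable $R$. In particular $\int\tr\sigma=1$.

By property (T) there are a compact set $\cK_0\subset\GT$ and a number $\kappa_0>0$ such that, in any unitary representation of $\GT$, a unit vector moved by at most $\kappa_0$ by each element of $\cK_0$ has inner product at least $\frac12$ with some invariant unit vector \cite[Proposition 1.1.9]{BHV08}. Put
\[
\cK=\{h^{-1}kh\,:\,k\in\cK_0,\ |h|\le1\}.
\]

Let $k\in\cK_0$ and $0<\eta\le1$. Given an observable $R$, set
\[
R'(x,z)=\iint\psi_\eta(g)\psi_1(h')R(gx,h'z)\,dg\,dh' .
\]
Then $\eta R'/C$ is a Lipschitz observable. Convolving $\psi_1$, or its left translate by $k$, on the left with $\psi_\eta$ changes it by at most $C\eta$ in $L^1(G)$. Therefore \eqref{eq:unfold} gives
\[
\int\tr\big((\sigma_k-\sigma)R\big)=\int\psi_1(h)\big(\omega_{kha}(R')-\omega_{ha}(R')\big)\,dh+O(\eta).
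\]
Writing $kha=h(h^{-1}kh)a$, we see that the difference in the integrand is at most $C\eta^{-1}N_n(h^{-1}kh)$ in absolute value. Taking $R=\operatorname{sign}(\sigma_k-\sigma)$ and using the Powers--St\o rmer inequality \cite{PS70}, we obtain
\[
\int\|\sigma_k^{1/2}-\sigma^{1/2}\|_{\mathrm{HS}}^2\le\int\tr|\sigma_k-\sigma|\le C\eta+C\varepsilon_0/\eta .
\]
Choose $\eta$ and then $\varepsilon_0$ so that the right-hand side is at most $\kappa_0^2$.

Let $z$ range over a fundamental domain for $\Gamma$, equipped with the measure $m$. Then $\sigma^{1/2}$ is a unit vector in $\Ind\theta\otimes L^2(m)$, where $\theta$ is the conjugation action of $\pi(\Gamma)$ on the Hilbert--Schmidt operators. We have shown that there is a $\GT$-invariant unit vector $\Psi$ with $|\langle\sigma^{1/2},\Psi\rangle|\ge\frac12$. By Lemma \ref{lem:inv}, the operator $\Psi(x,z)=\Psi(z)$ is independent of $x$ and commutes with $\pi(\Gamma)$. Hence $d=\dim\varphi$ is finite and $\Psi(z)\in1\otimes M_d(\C)$. In particular $\|\Psi(z)\|^2\le\|\Psi(z)\|_{\mathrm{HS}}^2/d$.

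Let $P(x,z)$ be the projection onto the range of $\sigma(x,z)$. Its rank is at most the number of $\gamma\in\Gamma$ with $x\gamma z^{-1}\in\operatorname{supp}F$. For each $z$, the average of this number over $x\in X$ is $\vol(\operatorname{supp}F)/\covol\Gamma$. It follows that
\[
\frac14\le\int\|P\Psi\|_{\mathrm{HS}}^2\le\int\operatorname{rank}P(x,z)\,\|\Psi(z)\|^2\le\frac{\vol(\operatorname{supp}F)}{d\cdot\covol\Gamma}.
\]
The support of $F$ lies in a ball of radius $Cn$. This completes the proof.
\end{proof}

\section{Loops and holonomy}\label{sec:loops}

In this section we fix a simple root $\alpha$ and omit it from the notation $L,V^\pm,H,\fh$. If an element of $G$ has the form $v\ell u$ with $v\in V^-$, $\ell\in L$ and $u\in V^+$, we call $\ell$ its \emph{holonomy}. These three letters always denote elements of these three groups.

\subsection*{Existence of non-trivial holonomy}
The qualitative part of the following lemma is a weak form of the theorem on Gauss decompositions with prescribed semisimple part \cite{CEG00}. We include a direct proof.

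\begin{lemma}\label{lem:holonomy}
Let $T\ge2$ and let $s\in G$ satisfy $\hgt(s)\le T$. There is an element $g\in G$ such that $gsg^{-1}=v\ell u$, where
\[
\|g\|,\|v\|,\|\ell\|,\|u\|\le T^C\qquad\text{and}\qquad\|(\Ad\ell-1)|_\fh\|\ge T^{-C}.
\]
\end{lemma}

\begin{proof}
All the conditions depend only on images under $\Ad$. We may therefore regard $G$ as a Zariski dense semi-algebraic subgroup of the adjoint group $\mathbf G$ of $\fg_\C$. We first find $g$ such that $\Ad\ell$ is non-trivial on $\fh$.

Fix $W\in B_\alpha$. Choose a Cartan subalgebra of $\fg_\C$ containing $W$, and a Borel subgroup $\mathbf B$ containing the corresponding torus, all of whose roots are non-negative on $W$. Then $\mathbf B\subset\mathbf L\mathbf V^+$, where boldface denotes complexification. Every element of $\mathbf G$ is conjugate into $\mathbf B$. So the Zariski open set of those $g$ with $gsg^{-1}\in\mathbf V^-\mathbf L\mathbf V^+$ is non-empty, and its intersection with $G$ is Zariski dense. For $g$ in this intersection the three components of $gsg^{-1}$ lie in $G$, by uniqueness. Suppose that the holonomy acts trivially on $\fh$ for all such $g$.

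The algebra $\fh_\C$ is a semisimple ideal in the Lie algebra of $\mathbf L$. So it contains the coroot $\beta^\vee$ of some simple root $\beta$ of $\mathbf B$, and $\beta(W)=0$. Consider the fundamental representation with highest weight $\varpi$ corresponding to $\beta$. Elements of $\mathbf G$ act on it up to scalars, which does not affect the argument. Let $w_0$ be a highest weight vector. Let $\lambda$ be a linear functional that is non-zero on the one-dimensional weight space of $\varpi-\beta$ and vanishes on the other weight spaces.

The element $u$ fixes $w_0$. The vector $\ell w_0$ lies in the top eigenspace of $W$, and $v$ changes it only by vectors in lower eigenspaces, on which $\lambda$ vanishes. Hence $\lambda(v\ell uw_0)=\lambda(\ell w_0)$. As $\ell$ commutes with $\beta^\vee$, the vector $\ell w_0$ has $\beta^\vee$-eigenvalue $1$, whereas $(\varpi-\beta)(\beta^\vee)=-1$. So $\lambda(\ell w_0)=0$. By Zariski density,
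\[
\lambda(gsg^{-1}w_0)=0\qquad\forall g\in\mathbf G .
\]
Replacing $g$ by $bg$ with $b\in\mathbf B$, we see that $\lambda$ vanishes on the $\mathbf B$-module generated by $gsg^{-1}w_0$. Suppose that this module is not $\C w_0$. Then it contains a weight vector $w_1\notin\C w_0$ which all the positive root vectors map into $\C w_0$. The weight of $w_1$ is $\varpi-\beta'$ for some simple root $\beta'$, and this is a weight only if $\beta'=\beta$. So $\lambda(w_1)\ne0$, which is impossible.

Thus $s$ preserves all the lines $g^{-1}\C w_0$. These form a connected family that spans the representation, so $s$ acts by a scalar. It follows that $\Ad s$ is trivial on the simple ideal of $\fg_\C$ containing $\beta^\vee$. As $s$ is real, $\Ad s$ is trivial on the simple ideal of $\fg$ containing $\fh$. This contradicts $\hgt(s)<\infty$.

It remains to obtain polynomial bounds. Let $\Theta(T)$ be the infimum of the numbers $D$ such that the conclusion holds for all $s$ of height at most $T$, with $D$ in place of $T^C$. The set of these $s$ is compact, and an element $g$ that works for $s$ also works for nearby elements. Hence $\Theta(T)$ is finite. The function $\Theta$ is non-decreasing, and it is semi-algebraic by the Tarski--Seidenberg theorem. It is therefore bounded by a power of $T$ \cite[Proposition 2.6.1]{BCR98}.
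\end{proof}

\subsection*{Surgery along loops}

\begin{defn*}
A \emph{field of loops} consists of a right $\Gamma$-invariant Borel set $E\subset G$ and a Borel map $\gamma:E\to\Gamma$ with $\gamma(x\gamma')=\gamma'^{-1}\gamma(x)\gamma'$ for all $\gamma'\in\Gamma$. The element $s(x)=x\gamma(x)x^{-1}$ depends only on $x\Gamma$. The field is \emph{$\eta$-close} to an element $s_0\in G$ if $|s(x)s_0^{-1}|\le\eta$ for all $x\in E$. Its \emph{weight} is
\[
\delta=\Big(\int_{E/\Gamma}|\varphi(\gamma(x))|^2\,dm(x)\Big)^{1/2}.
\]
\end{defn*}

The following is the key step of the paper.

\begin{prop}\label{prop:surgery}
There is a constant $C_1=C_1(G)\ge1$ with the following property. Let $T\ge2$ and $0<\eta\le T^{-C_1}$. Suppose that $g_0s_0g_0^{-1}=v_0\ell_0u_0$, where $\|g_0\|,\|v_0\|,\|\ell_0\|,\|u_0\|\le T$. If some field of loops of weight $\delta>0$ is $\eta$-close to $s_0$, then
\begin{equation}
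N_n(\ell_0)\le T^C\eta+\eta^{-C}\delta^{-1}n^{-(r-1)/2}\qquad\forall n\ge1 .
\end{equation}
\end{prop}

\begin{proof}
Write $a=a_n$ and $f(g)=\psi_\eta(gg_0^{-1})$. Note that powers of $T$ can be absorbed into $\eta^{-C}$.

\emph{Step 1: coordinates.} Let $g\in\operatorname{supp}f$ and $|ss_0^{-1}|\le\eta$. Then $gsg^{-1}=v_0k\ell_0u_0$ with $|k|\le T^C\eta$. If $C_1$ is large, then $k$ lies in a fixed identity neighborhood on which the decomposition $k=v_1\ell_1u_1$ is defined and smooth. Therefore
\[
gsg^{-1}=v\ell u,\qquad\text{where}\quad v=v_0v_1,\quad\ell=\ell_1\ell_0,\quad u=\ell_0^{-1}u_1\ell_0u_0 .
\]
These formulas show that
\begin{equation}\label{eq:close}
|\ell\ell_0^{-1}|\le T^C\eta,\qquad\|\log v\|,\|\log u\|\le T^C .
\end{equation}
They also show that the derivatives of $v,\ell,u$ with respect to $g$, up to any fixed order, are bounded by $T^C$.

For fixed $s$ consider the map $g\mapsto g'=ug$. We have
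\[
g'sg'^{-1}=u\,\ell\,(\ell^{-1}v\ell).
\]
So $u$ is the first component of $g'sg'^{-1}$ in $V^+LV^-$, and the map has the explicit inverse $g'\mapsto u^{-1}g'$. It is therefore a diffeomorphism from $\{g:gsg^{-1}\in V^-LV^+\}$ onto $\{g':g'sg'^{-1}\in V^+LV^-\}$. The preceding argument, applied to $V^+LV^-$, bounds the derivatives of the inverse by $T^C$ on the image of $\operatorname{supp}f$. For each $h\in G$ we may thus write
\begin{equation}\label{eq:jacobian}
f(g)\,\psi_\eta(h\ell^{-1})\,dg=w_h(g',s)\,dg' .
\end{equation}
The function $w_h(\cdot,s)\ge0$ is smooth and supported in the unit ball around $u_0g_0$. Its derivatives up to the order used in $\cS$ are bounded by $\eta^{-C}$, uniformly in $h$ and $s$. It vanishes unless $|h\ell_0^{-1}|\le1$.

\emph{Step 2: going around a loop.} Let $R_0$ be a Lipschitz observable and put
\[
R(x,z)=\int\psi_\eta(k)R_0(kx,z)\,dk .
\]
Then $\|R-R_0\|\le\eta$, and $R/C$ is a Lipschitz observable. Moreover
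\begin{equation}\label{eq:kernel}
Y^R_{\ell a}=\int\psi_\eta(h\ell^{-1})\,Y^{R_0}_{ha}\,dh .
\end{equation}
Define two functions on $G$, which vanish off $E$, by
\[
U_+(x)=\overline{\varphi(\gamma(x))}\,\pi(\gamma(x))\xi,\qquad U_-(x)=\varphi(\gamma(x))\,\pi(\gamma(x))^{-1}\xi .
\]
They belong to $\Ind c$ and satisfy $\|U_\pm\|=\delta$. Pointwise on $E$ we have $\langle U_\pm(x),\xi\rangle=|\varphi(\gamma(x))|^2$, so that $\langle U_\pm,\one\rangle=\delta^2$.

By self-adjointness and \eqref{eq:equiv},
\begin{equation}\label{eq:loop}
\langle R(y,z)\xi,\pi(\gamma)\xi\rangle=\langle\pi(\gamma)^{-1}\xi,R(y\gamma,z)\xi\rangle\qquad\forall y,z\in G,\ \gamma\in\Gamma .
\end{equation}
Let $x\in E$, $g\in\operatorname{supp}f$ and $b\in\exp(nB_\alpha)$, and write $gs(x)g^{-1}=v\ell u$. We apply \eqref{eq:loop} with
\[
y=bgx,\qquad z=a^{-1}bgx,\qquad\gamma=\gamma(x).
\]
Put $z'=a^{-1}bugx$. Since $b$ commutes with $\ell$,
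\[
y\gamma=bv\ell ugx=(bvb^{-1})\,\ell az',\qquad z'=(a^{-1}bub^{-1}a)\,z .
\]
By \eqref{eq:box} and \eqref{eq:close}, both elements in parentheses are within $T^Ce^{-n}$ of the identity. Hence $R(y\gamma,z)\xi$ is within $T^Ce^{-n}$ of $Y^R_{\ell a}(z')$. Multiplying \eqref{eq:loop} by $\varphi(\gamma)$ gives
\begin{equation}\label{eq:pointwise}
\big\langle Y_a^R(a^{-1}bgx),U_+(x)\big\rangle=\big\langle U_-(x),Y^R_{\ell a}(a^{-1}bugx)\big\rangle+O\big(T^Ce^{-n}\|U_-(x)\|\big).
\end{equation}

\emph{Step 3: averaging.} Both inner products in \eqref{eq:pointwise} depend only on $x\Gamma$. Integrate over $E/\Gamma$ and against $f(g)\,dg$. On the right-hand side use \eqref{eq:kernel} and then the change of variables \eqref{eq:jacobian}. The result is
\begin{equation}\label{eq:integrated}
\big\langle aY_a^R,\,bU\big\rangle=\int_{|h\ell_0^{-1}|\le1}\big\langle bU_h,\,aY^{R_0}_{ha}\big\rangle\,dh+O(T^Ce^{-n}\delta),
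\end{equation}
where
\[
U=\int f(g)\,gU_+\,dg,\qquad U_h=\int g'\big(w_h(g',s(\cdot))\,U_-\big)\,dg' .
\]
These vectors of $\Ind c$ \emph{do not depend on $b$}. They are smooth, because derivatives along $G$ fall on $f$ and on $w_h$. By Step 1 we have $\cS(U),\cS(U_h)\le\eta^{-C}\delta$.

Average \eqref{eq:integrated} over $b$ and apply Lemma \ref{lem:average} to $U$ and to each $U_h$. The vectors $aY_a^R$ and $aY_{ha}^{R_0}$ have norm at most one, and no regularity is required of them. Since $\langle U,\one\rangle=\delta^2$, we get
\[
\delta^2\omega_a(R)=\int\langle U_h,\one\rangle\,\omega_{ha}(R_0)\,dh+O\big(\eta^{-C}\delta\,n^{-(r-1)/2}\big).
\]
Using \eqref{eq:jacobian} and \eqref{eq:kernel} in the opposite direction, we see that the last integral equals
\[
\int_{E/\Gamma}|\varphi(\gamma(x))|^2\int f(g)\,\omega_{\ell a}(R)\,dg\,dm(x).
\]
By \eqref{eq:close} this is $\delta^2\big(\omega_{\ell_0a}(R)+O(T^C\eta)\big)$. To conclude, divide by $\delta^2$ and replace $R$ by $R_0$, at a cost of $2\eta$.
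\end{proof}

\subsection*{Generation by holonomies}
It remains to pass from the conjugates of one holonomy to the whole group $H$.

\begin{lemma}\label{lem:generate}
Let $T\ge2$ and $\varepsilon>0$. Let $\ell\in L$ satisfy $\|\ell\|\le T$ and $\|(\Ad\ell-1)|_\fh\|\ge1/T$. Suppose that $N_n(k\ell k^{-1})\le\varepsilon$ for all $k\in H$ with $|k|\le2$. Then $N_n(\exp Z)\le T^C\sqrt\varepsilon$ for all $Z\in\fh$ with $\|Z\|\le1$.
\end{lemma}

\begin{proof}
Since $N_n\le2$, we may assume that $\varepsilon$ is smaller than a suitable negative power of $T$. Choose $Z_0\in\fh$ with $\|Z_0\|\le T$ such that $Z_1=Z_0-\Ad(\ell)Z_0$ is a unit vector. The algebra $\fh$ is simple, so it is spanned by the vectors $\Ad(k)Z_1$ with $k\in H$ and $|k|\le1$. By compactness of the unit sphere of $\fh$ we may write
\[
Z=\sum_{i=1}^q\lambda_i\Ad(k_i)Z_1,\qquad q=\dim\fh,\quad|\lambda_i|\le C,\quad k_i\in H,\quad|k_i|\le1 .
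\]
Let $j=\lceil\varepsilon^{-1/2}\rceil$ and $k_i'=k_i\exp(\lambda_iZ_0/j)$. Then $|k_i'|\le2$. Consider the elements
\[
g_i=(k_i'\ell k_i'^{-1})(k_i\ell k_i^{-1})^{-1}=k_i\exp(\lambda_iZ_0/j)\exp(-\lambda_i\Ad(\ell)Z_0/j)\,k_i^{-1}.
\]
Lemma \ref{lem:N} gives $N_n(g_i)\le T^C\varepsilon$. By the Baker--Campbell--Hausdorff formula, $\exp(Z/j)=g_1\cdots g_qk$ with $|k|\le T^Cj^{-2}$. Hence $N_n(\exp(Z/j))\le T^C\varepsilon$. The first $j$ powers of $\exp(Z/j)$ lie in a fixed compact set. So Lemma \ref{lem:N} gives $N_n(\exp Z)\le Cj\,T^C\varepsilon\le T^C\sqrt\varepsilon$.
\end{proof}

\section{Character bounds}\label{sec:proofs}

We first prove the uniform statement and then deduce the others from it.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Suppose that $G$ is not simple and $\dim\varphi=\infty$. Then $\varphi$ vanishes off the center \cite{BBHP22,BBH23}; see also \cite[\S6]{LSV23}. Central elements have infinite height, so $M_T=0$. We may therefore work under the assumption made in \S\ref{sec:prelim}.

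Let $\delta_0=\|M_T\|_{L^2(m)}\le1$ and assume that $\delta_0>0$. For each $x$ in a Borel fundamental domain with $M_T(x\Gamma)>0$, let $\gamma(x)$ be the first element, in some enumeration of $\Gamma$, that attains the maximum defining $M_T$. This extends to a field of loops of weight $\delta_0$ with $\hgt(s(x))\le T$.

Let $\eta=T^{-C_2}$, where $C_2$ is a large constant to be chosen. The set $\{\hgt\le T\}$ is covered by at most $\eta^{-C}$ balls of radius $\eta$ centered in that set. Restricting the field of loops to one of these balls, we obtain a field of weight $\delta\ge\eta^C\delta_0$ that is $\eta$-close to an element $s_0$ with $\hgt(s_0)\le T$.

Fix $\alpha\in\Pi$ and apply Lemma \ref{lem:holonomy} to $s_0$. It gives a decomposition $gs_0g^{-1}=v\ell u$. For $k\in H_\alpha$ with $|k|\le2$, the element $(kg)s_0(kg)^{-1}$ has holonomy $k\ell k^{-1}$. Its three components and the element $kg$ have norm at most $T^C$. If $C_2$ is large enough then Proposition \ref{prop:surgery} applies, and yields
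\[
N_n(k\ell k^{-1})\le\varepsilon,\qquad\text{where}\quad\varepsilon=T^C\eta+\eta^{-C}\delta_0^{-1}n^{-(r-1)/2}.
\]
The constants $C$ here do not depend on $C_2$. By Lemma \ref{lem:generate} we have $N_n\le T^C\sqrt\varepsilon$ on the compact symmetric set
\[
\Sigma=\bigcup_{\alpha\in\Pi}\{\exp Z\,:\,Z\in\fh_\alpha,\ \|Z\|\le1\}.
\]
This set generates $\GT$. By the Baire category theorem, some fixed power of $\Sigma$ contains the compact set $\cK$ of Proposition \ref{prop:dimension}. So Lemma \ref{lem:N} shows that $N_n\le T^C\sqrt\varepsilon$ on $\cK$.

Choose $C_2$ and then $C_3$ large enough, depending only on $G$, and take
\[
n=\big\lceil(T^{C_3}/\delta_0)^{2/(r-1)}\big\rceil .
\]
Then $N_n\le\varepsilon_0$ on $\cK$. Proposition \ref{prop:dimension} now gives
\[
\log(2+\dim\varphi\cdot\covol\Gamma)\le Cn\le C\,(T^{C_3}/\delta_0)^{2/(r-1)}.
\]
Raising this to the power $r-1$ proves the theorem.
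\end{proof}

\subsection*{A fixed lattice}
In this subsection the constants may depend on $\Gamma$.

\begin{lemma}\label{lem:liouville}
Let $\Gamma$ be an irreducible lattice in $G$. Then $\hgt(\gamma)\le C\|\gamma\|^C$ for all $\gamma\in\Gamma\setminus\mathrm{Z}(G)$.
\end{lemma}

\begin{proof}
By the arithmeticity theorem \cite[Chapter IX]{Mar91} there are a number field $k$ and an absolutely simple adjoint $k$-group $\mathbf J$ with the following properties. The simple factors of $G$ correspond to the archimedean places at which $\mathbf J$ is non-compact, and $\Ad\Gamma$ is a subgroup of $\mathbf J(k)$ commensurable with the group of integral points. In a $k$-basis of the Lie algebra of $\mathbf J$, the entries of all the matrices $\Ad\gamma-1$ lie in one fractional ideal.

If $\gamma$ is not central, then some entry is non-zero. The norm of this entry from $k$ to $\mathbb Q$ is bounded away from zero, and its absolute value at each archimedean place is at most $C\|\gamma\|$. So its absolute value at each archimedean place is at least $C^{-1}\|\gamma\|^{-C}$.
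\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:nst}]
Fix a bounded identity neighborhood $\Omega\subset G$ that injects into $G/\Gamma$. Let $\gamma\in\Gamma\setminus\mathrm{Z}(G)$. By Lemma \ref{lem:liouville} we have $\hgt(x\gamma x^{-1})\le T$ for all $x\in\Omega$, where $T=C\|\gamma\|^C\ge2$. Hence
\[
\int_XM_T^2\,dm\ge m(\Omega\Gamma)\,|\varphi(\gamma)|^2 ,
\]
and Theorem \ref{thm:main} follows from Theorem \ref{thm:uniform}.

Next let $\Lambda<\Gamma$ have finite index, and consider the trivial character of the lattice $\Lambda$. The sets $\Omega t\Lambda$, for $t\Lambda\in\Gamma/\Lambda$, are disjoint in $G/\Lambda$. Each has normalized measure $m(\Omega\Gamma)/[\Gamma:\Lambda]$. If $\gamma$ fixes $t\Lambda$, then $t^{-1}\gamma t\in\Lambda$, so that $M_T=1$ on $\Omega t\Lambda$. Theorem \ref{thm:uniform} applied to $\Lambda$ therefore gives Item (1) of the corollary.

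Item (2) is the special case $\Lambda=\langle\!\langle\gamma\rangle\!\rangle$. This subgroup has finite index by Margulis' theorem, and $\gamma$ fixes every point of $\Gamma/\Lambda$.
\end{proof}

\subsection*{Varying lattices}

\begin{proof}[Proof of Corollary \ref{cor:bs}]
Suppose that the image of $x\in G$ lies in $M_{<\varrho}$. Then $x\Gamma x^{-1}$ contains an element $s\ne e$ with $\|s\|\le e^{C\varrho}$. If $\|\Ad s-1\|<\frac14$, replace $s$ by its first power with $\|\Ad s^j-1\|\ge\frac14$. Such a power exists, since no non-trivial subgroup of $\mathrm{GL}(\fg)$ lies within distance $\frac14$ of the identity. It satisfies $\|\Ad s^j-1\|\le\frac34$. In both cases $x\Gamma x^{-1}$ contains an element of height at most $T=4e^{C\varrho}$. Now apply Theorem \ref{thm:uniform} to the trivial character.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plancherel}]
Let $\varphi=\frac1d\tr\pi_0$. By the trace formula for a compact quotient, the left-hand side equals
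\[
f(e)+\int_X\sum_{\gamma\ne e}f(x\gamma x^{-1})\,\varphi(\gamma)\,dm(x).
\]
The assumption on $\mathcal U$ bounds the number of non-zero terms in the sum in terms of $f$ and $\mathcal U$. It also bounds the heights of the corresponding elements $x\gamma x^{-1}$ by some $T=T(f,\mathcal U)$. So the integral is $O_{f,\mathcal U}(\int_XM_T\,dm)$. We conclude by the Cauchy--Schwarz inequality and Theorem \ref{thm:uniform}.
\end{proof}

\end{document}
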